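\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[letterpaper,hmargin=1in,vmargin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{restated}{Theorem \ref{main}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Hr}{H_{\rm row}}
\newcommand{\Hc}{H_{\rm col}}
\newcommand{\br}{\beta_{\rm row}}
\newcommand{\bc}{\beta_{\rm col}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Mixing Time of the Feistel Shuffle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In each round of a balanced Feistel network on $2n$ bits, a fresh random function of one half of the input is added to the other half. This shuffles a deck of $N^2$ cards, where $N=2^n$. The security theorems that descend from the work of Luby and Rackoff control the joint law of $q$ cards only for $q<N$, however many rounds are used. For larger $q$, counting shows that about $2q/N$ rounds are necessary. We show that the counting bound is correct up to a power of $\log N$ for every $q\ge N$. Any $q\le N^2-2$ cards are mixed after $O((q/N+\log N)\log^4N)$ rounds, even against adaptive queries in both directions, and the entire deck is close to a uniform even permutation after $O(N\log^3N)$ rounds.
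\end{abstract}

\section{Introduction}

The Feistel network \cite{feistel} is the construction behind DES and many later ciphers. We study the version with independent random round functions, introduced by Luby and Rackoff \cite{LR}, and regard it as a shuffle. Let $Z=\mathbb{F}_2^n$ and $N=2^n$, and put one card at each position of the square $Z\times Z$. In a \emph{row round} we choose $f:Z\to Z$ uniformly at random and send the card at $(x,y)$ to $(x,y+f(x))$. In a \emph{column round} we choose $g:Z\to Z$ uniformly at random and send the card at $(x,y)$ to $(x+g(y),y)$. The \emph{Feistel shuffle} alternates independent row and column rounds, beginning with a row round. Up to exchanging the names of the two halves, this is the usual balanced Feistel network.

The basic question is how many rounds it takes to mix $q$ given cards. Luby and Rackoff showed that three rounds suffice when $q\ll\sqrt N$. Maurer and Pietrzak \cite{MP} reached $q=N^{1-\epsilon}$ with a number of rounds depending on $\epsilon$. Patarin \cite{patarin} treated $q\ll N$ with five or six rounds, and Hoang and Rogaway \cite{HR} gave a coupling proof of a bound that decays geometrically in the number of rounds when $q<N/4$. These bounds say nothing once $q\ge N$, which is only the square root of the size of the deck. At that point the cards have to share rows, and so they have to share values of the round functions. Ciphers with proofs of security for nearly the whole domain have therefore been built from other shuffles \cite{MRS,HMR,RY}. One of these is the Thorp shuffle, a maximally unbalanced Feistel network, whose mixing time was recently shown to be logarithmic \cite{openai}.

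For the balanced network, Even and Goldreich \cite{EG} proved that the rounds generate the alternating group. So every barrier in $q$ is eventually passed, and the problem is to find out when. A round uses $N\log_2N$ random bits, and so at least about $2q/N$ rounds are needed. We prove that this many rounds, times a power of $\log N$, are enough. In particular, for $0<\alpha<1$ it takes $N^{\alpha+o(1)}$ rounds to mix $N^{1+\alpha}$ cards, and it takes $N^{1+o(1)}$ rounds to mix the deck. To our knowledge the exponent was not known in any of these cases. We do not determine the power of the logarithm.

Our starting point is the idea that Blumberg, Morris and Oberschelp \cite{BMO} used for the overlapping cycles shuffle, building on Morris \cite{morris} and Senda \cite{senda}. When two moves fail to commute by a 3-cycle, the shuffle contains \emph{3-collisions}, which are fair choices between a 3-cycle and the identity. The decay of entropy of the whole deck then comes down to a statement about three cards. The commutator of a shift of one row and a shift of one column is a 3-cycle. This is the setting of Diaconis's torus shuffle, which moves one line at a time by one unit. That shuffle was analyzed with collisions in \cite{BMS}, and Shang \cite{shang} obtained the conjectured bound for it by comparison with rearranging an entire line. (H\aa stad \cite{hastad} studied the shuffle that rearranges all rows, and then all columns, by uniform permutations.)

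The Feistel shuffle shifts all $N$ lines at once, and changing one value of a round function displaces $N$ cards. So its collisions cannot be read off from the coin flips. We obtain them from an operator inequality instead, and we obtain about $N/\log^2N$ of them in each round. Because of this we use the entropy of order two, and we do not use Senda's theorem itself.

For $n\ge2$ a shift of a row is a product of an even number of transpositions. Convergence of the entire deck will therefore always mean convergence to the uniform distribution on the even permutations. Parity has no effect on the law of $q\le N^2-2$ cards.

\section{Main Theorem}

Let $\pi_r$ be the random permutation given by $r$ rounds, and let $d(r)$ be its total variation distance from a uniform even permutation. Let $\Omega_q$ be the set of ordered $q$-tuples of distinct positions. Let $d_q(r)$ be the maximum, over $\omega\in\Omega_q$, of the total variation distance between $\pi_r\omega$ and a uniform element of $\Omega_q$. Both distances are nonincreasing in $r$, and $d_q(r)\le d(r)$ for $q\le N^2-2$.

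\begin{theorem}\label{main}
There is a universal constant $\mathcal{A}$ such that the following hold for all sufficiently large $n$.
\begin{enumerate}
\item[(a)] If $r\ge\mathcal{A}Nn^3$, then $d(r)\le1/N$.
\item[(b)] If $1\le q\le N^2-2$ and $r\ge\mathcal{A}(q/N+n)n^4$, then $d_q(r)\le1/N$.
\end{enumerate}
\end{theorem}

To see how far this can be from the truth, note that $\pi_r$ takes at most $N^{rN}$ values, while $|\Omega_q|\ge(N^2!)^{q/N^2}\ge(N^2/e)^q$. Hence
\begin{equation*}
d_q(r)\ge1-N^{rN}(e/N^2)^q .
\end{equation*}
For each fixed $\epsilon>0$ and for $q\ge N$, the right side tends to $1$ if $r\le(2-\epsilon)q/N$. So the mixing time of the deck lies between $(2-o(1))N$ and $\mathcal{A}Nn^3$. Part (b) is tight up to a factor $O(n^4)$ for $q\ge nN$, and up to a factor $O(n^5)$ for all $q\ge N$.

The theorem also gives security in the usual cryptographic sense. Consider a computationally unbounded adversary who makes $q$ adaptive queries to a permutation and its inverse, and then accepts or rejects. Its \emph{advantage} is the difference between its acceptance probabilities for $\pi_r$ and for a uniform permutation.

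\begin{corollary}\label{cca}
Let $n$ and $q$ be as in Theorem \ref{main}(b), and let $r_0\ge\mathcal{A}(q/N+n)n^4$ be an even integer. If $k\ge1$ is an integer and $r\ge2kr_0$, then every such adversary has advantage at most $4(2/N)^k$.
\end{corollary}

Throughout the paper $n$ is sufficiently large. The letters $c$ and $C$ denote positive universal constants that may change from line to line, and numbered constants do not change.

\section{Movement of Rows and Columns: Intuition and Notation}

We give $\Omega_q$ the uniform probability measure. A permutation $g$ of the positions acts unitarily on $L^2(\Omega_q)$ by $(gu)(\omega)=u(g^{-1}\omega)$. The value $q=N^2$ is allowed, and gives the regular representation. For self-adjoint operators, $A\le B$ means that $B-A$ is positive semidefinite.

The possible row rounds form a group, as do the possible column rounds. Let $\Pi_R$ and $\Pi_C$ be the averages over these two groups. They are orthogonal projections, and a round multiplies the density of the $q$ cards by $\Pi_R$ or by $\Pi_C$. In general, the average $Q$ over a finite group $G$ is an orthogonal projection with
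\begin{equation}\label{proj}
\ip{u}{(1-Q)u}=\tfrac12\E_{g\in G}\norm{gu-u}^2,\qquad
\norm{gu-u}\le2\norm{(1-Q)u}\quad\text{for all }g\in G .
\end{equation}
Passing to a subgroup makes $Q$ larger. This allows us to discard most of the randomness of a column round, and keep only a part that cuts the square into separate pieces.

\begin{definition}
Fix a nonzero $\xi\in Z$ and a decomposition $Z=T\oplus W$ with $|T|=4$. A \textbf{row pair} is a set $P=\{x,x+\xi\}\times Z$. We identify it with $\{0,1\}\times Z$. For $w\in W$, the \textbf{cell} $w$ of $P$ is $\{0,1\}\times(T+w)$. We identify every cell with the eight-point set $F=\{0,1\}\times T$.
\end{definition}

There are $N/2$ row pairs, and each has $|W|=N/4$ cells. For $S\subseteq W$, let $\kappa_S$ be the column round which adds $\xi$ to the first coordinate in the columns $y\in S$, and leaves the other columns alone. The permutations $\kappa_S$ form a group, so
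\begin{equation}\label{censor}
\Pi_C\le\E\,\kappa_S\qquad\text{for $S$ a uniform subset of $W$.}
\end{equation}
Once $S$ is fixed, $\kappa_S$ and the row rounds never move a card out of its row pair, and different row pairs behave independently. Our aim is to find a collision in each of them. We will use the following 3-cycles.

\begin{definition}
A \textbf{row triple} in $P$ is a random 3-cycle $\gamma=(a\ a'\ b)$ chosen as follows. The position $a$ is uniform in $P$, the position $a'$ is uniform among the three other positions in the same row and cell as $a$, and $b$ is uniform in the other row of $P$. We put
\begin{equation*}
\Delta_P=\E(1-\gamma),\qquad\Hr=\sum_P\Delta_P .
\end{equation*}
Column pairs, column triples and $\Hc$ are defined by exchanging the two coordinates.
\end{definition}

The law of $\gamma$ is invariant under inversion, so $\ip{u}{\Delta_Pu}=\frac12\E\norm{\gamma u-u}^2$. The operator $e^{-t\Hr}$ describes a shuffle in which every row pair undergoes 3-collisions at rate $2$ for time $t$. Section \ref{pairsection} shows that the Feistel shuffle dominates this shuffle, and likewise the one for columns. The fewer cards a row pair holds, the longer the time $t$ that we can take, because a collision can then be aimed at a card and not at an empty position. So we need to know that the cards spread out.

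\begin{definition}
Given $m\ge1$, let $\br$ be multiplication by the indicator that every row pair holds at most $m$ cards. Define $\bc$ in the same way for column pairs.
\end{definition}

\begin{lemma}\label{balance}
Let $m=12q/N+60n$. Starting from any $\omega\in\Omega_q$, the probability that some row pair holds more than $m$ cards after a column round is at most $N^{-29}$. The same is true with rows and columns exchanged.
\end{lemma}

\begin{proof}
Fix a row. A column holding $k$ cards sends a card to this row with probability $k/N$, and it never sends two. The columns are independent. So the number $X$ of cards in the row is a sum of independent indicators with mean $\mu=q/N$. For $t\ge6\mu$ the Chernoff bound gives $\Prob(X\ge t)\le(e\mu/t)^t\le2^{-t}$. Take $t=m/2\ge30n$ and sum over the $N$ rows.
\end{proof}

\section{3-Collisions in a Pair of Rows}\label{pairsection}

The permutation $\kappa_S$ acts on about half of the cells of a row pair, and we want to act on just one. The plan is to shift the rows so as to produce translates of $S$, and to intersect about $\log m$ of these translates. For this we need $S$ to be nearly independent of each of its translates.

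\begin{definition}
A set $S\subseteq W$ is \textbf{good} if $|S|/|W|\ge\frac12-\frac1n$, and $|S\cap(S+v)|/|W|\le\frac14+\frac1n$ for every nonzero $v\in W$.
\end{definition}

\begin{lemma}\label{good}
A uniform subset of $W$ fails to be good with probability at most $\eta:=e^{-N/(5n^2)}$.
\end{lemma}

\begin{proof}
For $v\ne0$ the sets $\{w,w+v\}$ partition $W$. So $|S\cap(S+v)|/|W|$ is an average of $|W|/2$ independent indicators with mean $\frac14$. By Hoeffding's inequality each of the $|W|$ conditions fails with probability at most $e^{-|W|/n^2}$, and $|W|=N/4$.
\end{proof}

For the next three lemmas, fix a row pair $P$ and a good set $S$. All operators act on functions of the positions of a fixed set of at most $m$ labelled cards lying in $P$, where $1\le m\le4N$. Let $R$ be the group of shifts $(i,y)\mapsto(i,y+v_i)$ of the two rows, and let $\Pi$ be the average over $R$. Let $\kappa$ be the restriction of $\kappa_S$ to $P$, which is an involution. Put
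\begin{equation*}
L=(\Pi\kappa\Pi)^2 .
\end{equation*}
For a permutation $\sigma$ of $F$ and a set $I\subseteq W$, let $\sigma_I$ apply $\sigma$ in every cell of $I$ and fix the other cells. Let $\Gamma\cong A_8$ be the alternating group of $F$, and let $Q_I$ be the average of $\sigma_I$ over $\sigma\in\Gamma$.

\begin{lemma}\label{translate}
For every $w\in W$ we have $1-Q_{S+w}\le C(1-L)$.
\end{lemma}

\begin{proof}
Fix $u$, and write
\begin{equation*}
\mathcal{E}=\ip{u}{(1-L)u}=\norm{(1-\Pi)u}^2+\norm{(1-\Pi)\kappa\Pi u}^2 .
\end{equation*}
By \eqref{proj}, every $g\in R$ satisfies $\norm{gu-u}\le2\sqrt{\mathcal{E}}$ and
\begin{equation*}
\norm{\kappa g\kappa u-u}\le2\norm{(1-\Pi)\kappa u}\le4\sqrt{\mathcal{E}} .
\end{equation*}
Let $t_0,t_1\in T$, and let $g\in R$ shift row $i$ by $t_i+w$. Then $g\kappa g^{-1}=\tau_{S+w}$, where $\tau$ is the transposition of $(0,t_0)$ and $(1,t_1)$. These sixteen transpositions generate the symmetric group of $F$. So every $\sigma\in\Gamma$ is a product of a bounded, even number of them. It follows that $\sigma_{S+w}$ is a product of a bounded number of elements of $R$ and $\kappa R\kappa$. The triangle inequality gives $\norm{\sigma_{S+w}u-u}\le C\sqrt{\mathcal{E}}$, and \eqref{proj} finishes the proof.
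\end{proof}

The commutator of $\sigma_I$ and $\rho_J$ acts only on the cells of $I\cap J$. This is how commutators compute conjunctions in Barrington's theorem \cite{barrington}. The next lemma is an averaged form of this fact. Its proof uses the absence of small representations, as in \cite{gowers}, to bound the angle between two fixed spaces, as in \cite{kassabov}.

\begin{lemma}\label{intersect}
For all $I,J\subseteq W$ we have $1-Q_{I\cap J}\le2(1-Q_I)+2(1-Q_J)$.
\end{lemma}

\begin{proof}
Let $D=I\cap J$, which we may assume is nonempty. Conjugation by $\sigma_I$ or by $\sigma_J$ sends $\rho_D$ to $(\sigma\rho\sigma^{-1})_D$. So each isotypic component of the action $\rho\mapsto\rho_D$ of $\Gamma$ is preserved by all $\sigma_I$ and $\sigma_J$, and we can treat these components one at a time. On the trivial component the left side is zero.

Consider the component of a nontrivial irreducible character $\chi$ of $A_8$. Its degree is $\chi(1)\ge7$. Let $u$ be a unit vector in this component with $Q_Iu=u$. We have $\rho_J=\rho_D\rho_{J\setminus I}$, and $\sigma_I$ commutes with $\rho_{J\setminus I}$. By Schur's lemma,
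\begin{equation*}
\ip{u}{\rho_Ju}=\E_{\sigma\in\Gamma}\ip{u}{\sigma_I\rho_J\sigma_I^{-1}u}
=\Big\langle u,\frac{\chi(\rho)}{\chi(1)}\,\rho_{J\setminus I}u\Big\rangle .
\end{equation*}
Since $\E_\rho|\chi(\rho)|^2=1$, averaging over $\rho$ gives $\norm{Q_Ju}^2\le1/7$. So on this component $\norm{Q_JQ_I}\le\frac12$. Any two orthogonal projections satisfy $Q_I+Q_J\le1+\norm{Q_JQ_I}$. Therefore $(1-Q_I)+(1-Q_J)\ge\frac12$ on this component, which is enough.
\end{proof}

We can now single out one card. It does not matter how many empty cells an intersection contains, so it is enough that it contains exactly one occupied cell. This is an isolation argument of the kind used by Valiant and Vazirani \cite{VV}.

\begin{lemma}\label{onepair}
We have $\Delta_P\le C\dfrac{mn^2}{N}(1-L)$.
\end{lemma}

\begin{proof}
Let $\ell$ be the least integer with $2^\ell\ge2e^{13}m$, so that $\ell\le2n$. Choose $w_1,\dots,w_\ell$ independently and uniformly from $W$, and let $I=\bigcap_i(S+w_i)$. Apply Lemma \ref{intersect} along a binary tree of depth $\lceil\log_2\ell\rceil$, and apply Lemma \ref{translate} at the leaves. For every value of $I$ this gives
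\begin{equation}\label{tree}
1-Q_I\le4^{\lceil\log_2\ell\rceil}C(1-L)\le Cn^2(1-L).
\end{equation}

The set $O$ of occupied cells is unchanged by every $\sigma_J$. On functions supported on a given value of $O$ we have $Q_J=Q_{J\cap O}$ for all $J$. Since $S$ is good and $\ell\le2n$, distinct cells $w,w'$ satisfy
\begin{equation*}
\Prob(w\in I)\ge\big(\tfrac12-\tfrac1n\big)^\ell\ge e^{-5}2^{-\ell},\qquad
\Prob(w,w'\in I)\le\big(\tfrac14+\tfrac1n\big)^\ell\le e^{8}4^{-\ell}.
\end{equation*}
As $|O|\le m$, every $w\in O$ has
\begin{equation*}
\Prob(I\cap O=\{w\})\ge e^{-5}2^{-\ell}-me^84^{-\ell}\ge c/m .
\end{equation*}
For $w\notin O$ the operator $1-Q_{\{w\}}$ vanishes on these functions. Hence $\E(1-Q_I)\ge(c/m)\sum_w(1-Q_{\{w\}})$, and \eqref{tree} gives
\begin{equation}\label{cells}
\sum_{w\in W}(1-Q_{\{w\}})\le Cmn^2(1-L).
\end{equation}

Let $\gamma=(a\ a'\ b)$ be a row triple, with $a$ in cell $w$ and $b$ in cell $w'$. Let $g\in R$ shift the row of $b$ by $w+w'$. Then $g\gamma g^{-1}=\sigma_{\{w\}}$ for a 3-cycle $\sigma\in\Gamma$. Also $w$ is uniform and independent of $g$. By \eqref{proj} and \eqref{cells},
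\begin{equation*}
\ip{u}{\Delta_Pu}=\tfrac12\E\norm{\sigma_{\{w\}}gu-gu}^2
\le2\,\E\ip{gu}{(1-Q_{\{w\}})gu}
\le\frac{Cmn^2}{|W|}\,\E\ip{gu}{(1-L)gu}.
\end{equation*}
Finally $g^{-1}Lg=L$, because $\Pi g=g\Pi=\Pi$.
\end{proof}

The gain from one row pair is small. The main result of this section says that the gains from all $N/2$ pairs multiply.

\begin{proposition}\label{collisions}
There is a constant $c_1$ such that the following holds. Let $1\le m\le4N$ and $s=c_1N/(mn^2)$. Then on $L^2(\Omega_q)$, for every $q\le N^2$,
\begin{equation*}
\br\Pi_R\Pi_C\Pi_R\br\le e^{-2s\Hr}+\eta,\qquad
\bc\Pi_C\Pi_R\Pi_C\bc\le e^{-2s\Hc}+\eta .
\end{equation*}
\end{proposition}

\begin{proof}
By symmetry we only prove the first inequality. By \eqref{censor} and Lemma \ref{good}, it is enough to show that $\br\Pi_R\kappa_S\Pi_R\br\le e^{-2s\Hr}$ for good $S$, since this operator has norm at most $1$ for every $S$.

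Split $L^2(\Omega_q)$ according to which cards lie in which row pair. The operators $\br$, $\Pi_R$, $\kappa_S$ and $\Hr$ preserve each summand. On a summand where some pair holds more than $m$ cards, the left side is zero. Any other summand is a tensor product over the row pairs, with one factor of the kind considered in Lemma \ref{onepair} for each pair. On it we have
\begin{equation*}
\Pi_R\kappa_S\Pi_R=\bigotimes_P\Pi\kappa\Pi\le\bigotimes_P|\Pi\kappa\Pi| .
\end{equation*}
If $c_1$ is small enough, Lemma \ref{onepair} gives
\begin{equation*}
0\le|\Pi\kappa\Pi|\le\frac{1+L}{2}\le1-2s\Delta_P\le e^{-2s\Delta_P}.
\end{equation*}
Tensor products preserve inequalities between positive semidefinite operators, and $\bigotimes_Pe^{-2s\Delta_P}=e^{-2s\Hr}$.
\end{proof}

\section{Movement of 3 Cards}

Collisions inside row pairs cannot mix the deck by themselves, and neither can collisions inside column pairs. In this section we show that the two kinds together are as effective as collisions among three uniformly chosen cards. Let $\Delta=\E(1-\gamma)$, where $\gamma$ is a uniform 3-cycle of the $N^2$ positions. The first step is a path comparison in the manner of Diaconis and Saloff-Coste \cite{DSC}.

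\begin{lemma}\label{three}
In every unitary representation, $\Hr+\Hc\ge cN\Delta$.
\end{lemma}

\begin{proof}
Let $\gamma=(z_1\ z_2\ z_3)$, where the $z_i$ are uniform and distinct. Let $z$ be the position in the row of $z_1$ and the column of $z_2$. By translation invariance, $z$ is uniform. Choose $b$ uniformly from the other row of the row pair containing $z_1$ and $z$. Choose $z_1'$ uniformly among the three other positions in the row and cell of $z_1$, and choose $z'$ in the same way for $z$. Then each of $(z_1\ z_1'\ b)$ and $(z\ z'\ b)$ is distributed as a row triple in a uniform row pair, and their supports meet. Join $z$ to $z_2$ by two column triples in the same way. Then repeat the whole construction to join $z_2$ to $z_3$.

We have built eight 3-cycles $\gamma_1,\dots,\gamma_8$. Their supports form a connected hypergraph on at most $24$ positions, among which are $z_1,z_2,z_3$. A set of 3-cycles with connected supports generates the alternating group on the union of the supports. So $\gamma$ is a word of bounded length in the $\gamma_i$, and
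\begin{equation*}
\norm{\gamma u-u}^2\le C\sum_{i=1}^8\norm{\gamma_iu-u}^2 .
\end{equation*}
Take expectations, and recall that there are $N/2$ pairs of each kind.
\end{proof}

Let $V_\lambda$ be the irreducible representation of the symmetric group indexed by the partition $\lambda$ of $N^2$. Write $d_\lambda$ for its dimension and $\lambda'$ for the transposed partition.

\begin{definition}
The \textbf{level} of $\lambda$ is $N^2-\max\{\lambda_1,\lambda_1'\}$.
\end{definition}

Roughly, the level is the number of cards that a function in $V_\lambda$ keeps track of. Only the trivial and sign representations have level $0$. By Lemma \ref{three} and Lemma \ref{content} in the appendix,
\begin{equation}\label{gap}
\Hr+\Hc\ge cj/N\qquad\text{on every $V_\lambda$ of level $j$.}
\end{equation}
This would be all we need if the two kinds of collisions took place at the same time. They take place one after the other, so we must show that $\Hr$ and $\Hc$ nearly commute. The reason is that a row triple and a column triple rarely share a position. We use a standard expansion from the theory of local Hamiltonians (see for example \cite{AKL}), and keep track of the number of cards. Write ${\rm ad}(X)=\Hr X-X\Hr$.

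\begin{lemma}\label{nested}
For $k\ge1$ and $u\in L^2(\Omega_j)$,
\begin{equation*}
|\ip{u}{{\rm ad}^k(\Hc)u}|\le(k+1)!\,(9/N)^{k+1}j\norm{u}^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Each of $\Hr$ and $\Hc$ is a weighted sum of terms $1-\gamma$. In each sum, the 3-cycles that move a given position have total weight $\frac N2\cdot\frac3{N^2}=\frac3{2N}$. Up to sign, ${\rm ad}^k(\Hc)$ is the sum of the nested commutators
\begin{equation*}
X=[\gamma_k,[\dots,[\gamma_1,\gamma_0]\dots]],
\end{equation*}
each taken with the product of the weights of the $\gamma_i$. Here $\gamma_0$ is a column triple, the others are row triples, and $[A,B]=AB-BA$. We have $X=0$ unless, for every $i\ge1$, the support of $\gamma_i$ meets the support of an earlier term. Call such a sequence connected.

Let $U$ be the union of the supports, and let $\nu_z$ be multiplication by the indicator that position $z$ holds a card. The operator $X$ has norm at most $2^k$. It commutes with the indicator that $U$ holds a card, and it annihilates functions supported where $U$ holds none. Therefore
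\begin{equation*}
|\ip{u}{Xu}|\le2^k\sum_{z\in U}\ip{u}{\nu_zu}.
\end{equation*}

Fix $z$. We bound the total weight of the connected sequences with $z\in U$. For each $i\ge1$ choose an earlier index whose support meets that of $\gamma_i$. This gives one of $k!$ trees on $\{0,\dots,k\}$. Root the tree at an index whose 3-cycle moves $z$, for which there are at most $k+1$ choices. Now sum over the 3-cycles, beginning at the leaves. The root contributes at most $3/(2N)$. Every other vertex must meet its parent, and so contributes at most $9/(2N)$. The total weight is thus at most $(k+1)!\,(9/(2N))^{k+1}$. The lemma follows because $\sum_z\nu_z=j$.
\end{proof}

\begin{proposition}\label{alternate}
There are constants $c_2,c_3$ such that, on every $V_\lambda$ of level $j$ and for $0\le s\le c_2N$,
\begin{equation*}
\norm{e^{-s\Hr}e^{-s\Hc}}\le e^{-c_3sj/N}.
\end{equation*}
\end{proposition}

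\begin{proof}
We may assume $j\ge1$. Transposing $\lambda$ does not affect the action of even permutations, so we may also assume $\lambda_1=N^2-j$. By Theorem \ref{young}, $V_\lambda$ is then a subrepresentation of $L^2(\Omega_j)$.

Fix $u_0\in V_\lambda$ and let $u_t=e^{-t\Hr}e^{-t\Hc}u_0$. Then
\begin{equation*}
\frac{du_t}{dt}=-\big(\Hr+e^{-t\Hr}\Hc e^{t\Hr}\big)u_t
=-\Big(\Hr+\Hc+\sum_{k\ge1}\frac{(-t)^k}{k!}{\rm ad}^k(\Hc)\Big)u_t .
\end{equation*}
By \eqref{gap} and Lemma \ref{nested},
\begin{equation*}
\frac12\frac{d}{dt}\norm{u_t}^2\le-\frac jN\Big(c-9\sum_{k\ge1}(k+1)(9t/N)^k\Big)\norm{u_t}^2 .
\end{equation*}
If $c_2$ is small and $t\le c_2N$, the expression in large parentheses is at least $c/2$. Integrating from $0$ to $s$ completes the proof.
\end{proof}

\section{Entropy Decay}

For a density $f$ on $\Omega_q$, the relative entropy of order two is $\log\norm{f}_2^2$. We show that it decays by grouping the rounds in fours. The first two rounds of a group supply column collisions at their end, and the last two supply row collisions at their beginning. Given $m$, put
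\begin{equation*}
B=\bc\Pi_C\Pi_R,\qquad A=\Pi_C\Pi_R\br .
\end{equation*}
Then $AB$ performs four rounds, and kills the process if some pair of rows or columns holds more than $m$ cards after the second round. Let $\mathcal{P}_j$ be the orthogonal projection of $L^2(\Omega_q)$ onto the sum of the isotypic components of level at least $j$.

\begin{lemma}\label{fourrounds}
There is a constant $c_4$ such that the following holds. Let $1\le m\le4N$ and $a=c_4/(mn^2)$. Then $\norm{A\mathcal{P}_jB}\le e^{-aj}$ for $1\le j\le mN$.
\end{lemma}

\begin{proof}
Let $s$ be as in Proposition \ref{collisions}, so that $s\le c_2N$. Put
\begin{equation*}
D_{\rm row}=e^{-s\Hr}+\sqrt\eta,\qquad D_{\rm col}=e^{-s\Hc}+\sqrt\eta .
\end{equation*}
Proposition \ref{collisions} gives $A^*A\le D_{\rm row}^2$ and $BB^*\le D_{\rm col}^2$. So $AD_{\rm row}^{-1}$ and $D_{\rm col}^{-1}B$ have norm at most $1$. The projection $\mathcal{P}_j$ commutes with $\Hr$ and $\Hc$, so Proposition \ref{alternate} gives
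\begin{equation*}
\norm{A\mathcal{P}_jB}\le\norm{D_{\rm row}\mathcal{P}_jD_{\rm col}}\le e^{-c_1c_3j/(mn^2)}+3\sqrt\eta .
\end{equation*}
Take $c_4=\min\{c_1c_3/2,1/20\}$. The first term is then at most $e^{-2aj}$. Since $j\le mN$, we have $e^{-aj}\ge\eta^{1/4}$. Since $a\ge c/(Nn^2)$, it follows that
\begin{equation*}
e^{-aj}-e^{-2aj}\ge\eta^{1/4}(1-e^{-a})\ge3\sqrt\eta .\qedhere
\end{equation*}
\end{proof}

When the entire deck is followed there is no killing, and each level can be treated separately. When only some of the cards are followed, the killing mixes the levels. In that case we use the fact that a density with large entropy has almost all of its norm on high levels, as in the spectral profile method \cite{GMT}.

\begin{restated}
There is a universal constant $\mathcal{A}$ such that the following hold for all sufficiently large $n$.
\begin{enumerate}
\item[(a)] If $r\ge\mathcal{A}Nn^3$, then $d(r)\le1/N$.
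\item[(b)] If $1\le q\le N^2-2$ and $r\ge\mathcal{A}(q/N+n)n^4$, then $d_q(r)\le1/N$.
\end{enumerate}
\end{restated}

\begin{proof}
(a) Take $q=N^2$ and $m=2N$. Then $\br=\bc=1$ and $AB=(\Pi_C\Pi_R)^2$. Every $V_\lambda$ occurs in $L^2(\Omega_q)$, so by Lemma \ref{fourrounds} the norm of $AB$ on a representation of level $j\ge1$ is at most $e^{-aj}$. The law of $\pi_{4k}$ is supported on even permutations. By Cauchy--Schwarz, the Plancherel formula and Corollary \ref{dimension},
\begin{equation*}
4\,d(4k)^2\le\frac12\sum_{\lambda\text{ of level}\ge1}d_\lambda\norm{(AB)^k|_{V_\lambda}}_{\rm HS}^2
\le\sum_{j\ge1}N^{4j}e^{-2ajk}.
\end{equation*}
For $k=\lceil4\log(N)/a\rceil=O(Nn^3)$, the right side is at most $2N^{-4}$.

\medskip\noindent
(b) If $q>N^2/4$ the claim follows from (a). So let $q\le N^2/4$, and take $m=12q/N+60n$. Then $m\le4N$ and $q\le mN$. By Theorem \ref{young}, every constituent $V_\lambda$ of $L^2(\Omega_q)$ has level $N^2-\lambda_1$, and the part of level $0$ consists of the constants.

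Let $f_0$ be the density of a point mass. Put $f_k=(AB)^kf_0$ and $h_k=f_k-1$. A column round does not change the number of cards in a column pair. So Lemma \ref{balance} applies to both of the tests in $AB$, and from any starting point $AB$ kills with probability at most $\delta=2N^{-29}$. In particular $0\le AB1\le1$ and $\norm{AB1-1}_2\le\sqrt\delta$. For $1\le j\le q$ we write
\begin{equation*}
h_{k+1}=A\mathcal{P}_jBh_k+A(1-\mathcal{P}_j)Bh_k+(AB1-1).
\end{equation*}
The first term is bounded by Lemma \ref{fourrounds}. We have $\norm{Bh_k}_1\le2$, so by Corollary \ref{dimension} the second term has norm at most $2N^{2j-2}$. Hence
\begin{equation}\label{high}
\norm{h_{k+1}}_2\le e^{-aj}\norm{h_k}_2+3N^{2j-2}.
\end{equation}
For $j=1$ we can do better. In this case $(1-\mathcal{P}_1)Bh_k$ is the constant $\E(Bf_k)-\E(B1)$, and both of these expectations lie in $[1-(k+1)\delta,1]$. Hence
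\begin{equation}\label{low}
\norm{h_{k+1}}_2\le e^{-a}\norm{h_k}_2+(k+1)\delta+\sqrt\delta .
\end{equation}

Let $t=\lceil5\log(N)/a\rceil$, and note that $(1-e^{-a})^{-1}\le N^{3/2}$. Applying \eqref{high} $t$ times with the same $j$ shows that
\begin{equation*}
\norm{h_k}_2\le2N^{4j}\quad\Longrightarrow\quad
\norm{h_{k+t}}_2\le2N^{-j}+3N^{2j-1/2}\le2N^{2j}.
\end{equation*}
Let $j_0$ be the largest power of $2$ that is at most $q$. Then $\norm{h_0}_2\le N^q\le2N^{4j_0}$. Use the implication for $j=j_0,j_0/2,\dots,1$ in turn. After at most $2n$ stages the norm is at most $2N^2$. Then apply \eqref{low} for $t$ more steps. The total number of steps is $k\le(2n+1)t=O(mn^4)$, which is less than $N^2$. We arrive at
\begin{equation*}
\norm{h_k}_2\le2N^{-3}+N^{3/2}\big(N^2\delta+\sqrt\delta\big)\le N^{-2}.
\end{equation*}
The true density after $4k$ rounds is within $k\delta$ of $f_k$ in $L^1$. The starting point was arbitrary, so $d_q(4k)\le\frac12(N^{-2}+k\delta)\le1/N$.
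\end{proof}

The passage to adaptive adversaries is standard (compare \cite{MPR,patarin}). We include it for completeness.

\begin{proof}[Proof of Corollary \ref{cca}]
Since $r_0$ is even, successive blocks of $r_0$ rounds are independent and identically distributed. Submultiplicativity of total variation distance gives $d_q(kr_0)\le\epsilon:=(2/N)^k$. Let $\pi$ and $\tilde\pi$ be independent copies of $\pi_{kr_0}$. In $\tilde\pi^{-1}\pi$ the two middle column rounds merge into one, so $\tilde\pi^{-1}\pi$ has the law of $\pi_{2kr_0-1}$. For $\omega,\omega'\in\Omega_q$, let $p$ and $p'$ be the laws of $\pi\omega$ and $\tilde\pi\omega'$. By Cauchy--Schwarz,
\begin{equation*}
\Prob(\tilde\pi^{-1}\pi\omega=\omega')=\sum_\zeta p(\zeta)p'(\zeta)
\ge\frac1{|\Omega_q|}\Big(\sum_\zeta\min\{p(\zeta),p'(\zeta)\}\Big)^2
\ge\frac{(1-2\epsilon)^2}{|\Omega_q|}.
\end{equation*}
Further rounds preserve this lower bound.

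We may assume that the adversary is deterministic and makes exactly $q$ queries, none of whose answers it already knows. A possible transcript then occurs exactly when the permutation sends a certain $\omega\in\Omega_q$ to a certain $\omega'\in\Omega_q$. So each transcript is at least $(1-2\epsilon)^2$ times as likely under $\pi_r$ as under a uniform permutation. The advantage is therefore at most $1-(1-2\epsilon)^2\le4\epsilon$.
\end{proof}

\appendix

\section{Appendix}

We collect here the facts about the symmetric group that were used above. Write $M=N^2$ for the number of positions. The first fact is a special case of Young's rule.

\begin{theorem}[{\cite[Chapter 2]{sagan}}]\label{young}
The representation $V_\lambda$ occurs in $L^2(\Omega_j)$ if and only if $\lambda_1\ge M-j$.
\end{theorem}

\begin{corollary}\label{dimension}
The sum of $d_\lambda^2$ over all $\lambda$ with $\lambda_1\ge M-j$ is at most $N^{4j}$. The sum of $d_\lambda^2$ over all $\lambda$ of level $j$ is at most $2N^{4j}$. If $q\le M/4$ and $u\in L^2(\Omega_q)$, then
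\begin{equation*}
\norm{(1-\mathcal{P}_j)u}_2\le N^{2j-2}\norm{u}_1 .
\end{equation*}
\end{corollary}

\begin{proof}
By Theorem \ref{young}, the sum of $d_\lambda$ over $\lambda_1\ge M-j$ is at most $|\Omega_j|\le N^{2j}$. This gives the first claim, and transposing gives the second.

The multiplicity of $V_\lambda$ in $L^2(\Omega_q)$ is at most $d_\lambda$. So the projection $1-\mathcal{P}_j$ has rank at most $N^{4(j-1)}$. It commutes with a transitive group action, so its kernel with respect to the uniform measure has constant diagonal, equal to the rank. Thus it sends the density of any point mass to a function whose squared norm is the rank. The last claim follows from the triangle inequality.
\end{proof}

The \emph{content} ${\rm ct}(b)$ of a box $b$ in a Young diagram is its column index minus its row index.

\begin{theorem}[\cite{jucys}]\label{jucys}
The sum of all 3-cycles acts on $V_\lambda$ as the scalar $\sum_{b\in\lambda}{\rm ct}(b)^2-\binom M2$.
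\end{theorem}

\begin{lemma}\label{content}
If $\lambda$ has level $j$, then $\Delta\ge cj/M$ on $V_\lambda$.
\end{lemma}

\begin{proof}
There are $M(M-1)(M-2)/3$ 3-cycles. Comparing Theorem \ref{jucys} for $\lambda$ and for the trivial representation, we see that $\Delta$ acts on $V_\lambda$ as the scalar
\begin{equation*}
\frac{3G}{M(M-1)(M-2)},\qquad\text{where }G=\sum_{i=0}^{M-1}i^2-\sum_{b\in\lambda}{\rm ct}(b)^2 .
\end{equation*}
We may assume that $\lambda_1=M-j\ge\lambda_1'$.

Suppose $j\le M/4$. The first row has contents $0,\dots,M-j-1$, and each of the other $j$ boxes has $|{\rm ct}(b)|\le j$. So $G\ge j((M-j)^2-j^2)\ge jM^2/2$.

Suppose $j>M/4$. List the boxes in the order given by a standard tableau, numbering them from $0$. Box number $i$ has $|{\rm ct}(b)|\le\min\{i,3M/4\}$. The terms with $i\ge7M/8$ then give $G\ge\frac M8\cdot\frac{13M^2}{64}\ge jM^2/40$.
\end{proof}

\begin{thebibliography}{99}

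\bibitem{AKL} I. Arad, T. Kuwahara and Z. Landau. Connecting global and local energy distributions in quantum spin models on a lattice. \emph{J. Stat. Mech.} (2016), 033301.

\bibitem{barrington} D. A. Barrington. Bounded-width polynomial-size branching programs recognize exactly those languages in $NC^1$. \emph{J. Comput. System Sci.} 38 (1989).

\bibitem{BMO} O. Blumberg, B. Morris and H. Oberschelp. Mixing time of the overlapping cycles shuffle. arXiv preprint, October 2023.

\bibitem{BMS} O. Blumberg, B. Morris and A. Senda. Mixing time of the torus shuffle. arXiv:2411.06006, 2024.

\bibitem{DSC} P. Diaconis and L. Saloff-Coste. Comparison techniques for random walk on finite groups. \emph{Ann. Probab.} 21 (1993).

\bibitem{EG} S. Even and O. Goldreich. DES-like functions can generate the alternating group. \emph{IEEE Trans. Inform. Theory} 29 (1983).

\bibitem{feistel} H. Feistel. Cryptography and computer privacy. \emph{Scientific American} 228 (1973).

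\bibitem{GMT} S. Goel, R. Montenegro and P. Tetali. Mixing time bounds via the spectral profile. \emph{Electron. J. Probab.} 11 (2006).

\bibitem{gowers} W. T. Gowers. Quasirandom groups. \emph{Combin. Probab. Comput.} 17 (2008).

\bibitem{hastad} J. H\aa stad. The square lattice shuffle. \emph{Random Structures Algorithms} 29 (2006).

\bibitem{HMR} V. T. Hoang, B. Morris and P. Rogaway. An enciphering scheme based on a card shuffle. CRYPTO 2012.

\bibitem{HR} V. T. Hoang and P. Rogaway. On generalized Feistel networks. CRYPTO 2010.

\bibitem{jucys} A.-A. A. Jucys. Symmetric polynomials and the center of the symmetric group ring. \emph{Rep. Math. Phys.} 5 (1974).

\bibitem{kassabov} M. Kassabov. Subspace arrangements and property T. \emph{Groups Geom. Dyn.} 5 (2011).

\bibitem{LR} M. Luby and C. Rackoff. How to construct pseudorandom permutations from pseudorandom functions. \emph{SIAM J. Comput.} 17 (1988).

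\bibitem{MP} U. Maurer and K. Pietrzak. The security of many-round Luby--Rackoff pseudo-random permutations. EUROCRYPT 2003.

\bibitem{MPR} U. Maurer, K. Pietrzak and R. Renner. Indistinguishability amplification. CRYPTO 2007.

\bibitem{morris} B. Morris. Improved mixing time bounds for the Thorp shuffle and $L$-reversal chain. \emph{Ann. Probab.} 37 (2009).

\bibitem{MRS} B. Morris, P. Rogaway and T. Stegers. How to encipher messages on a small domain. CRYPTO 2009.

\bibitem{openai} OpenAI. Optimal-order mixing of the Thorp shuffle. Preprint, github.com/openai/math, September 2026.

\bibitem{patarin} J. Patarin. Security of random Feistel schemes with 5 or more rounds. CRYPTO 2004.

\bibitem{RY} T. Ristenpart and S. Yilek. The mix-and-cut shuffle: small-domain encryption secure against $N$ queries. CRYPTO 2013.

\bibitem{sagan} B. E. Sagan. \emph{The Symmetric Group}, second edition. Springer, 2001.

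\bibitem{senda} A. E. Senda. \emph{A Mixing Time Bound for the Diaconis Shuffle}. PhD thesis, 2022.

\bibitem{shang} C. Shang. Mixing time and logarithmic Sobolev inequalities for the torus shuffle. arXiv:2611.29602, 2026.

\bibitem{VV} L. G. Valiant and V. V. Vazirani. NP is as easy as detecting unique solutions. \emph{Theoret. Comput. Sci.} 47 (1986).

\end{thebibliography}

\end{document}
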